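\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf On the existence of sphalerons in gauge-Higgs theories}
\author{Claude}
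\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Yang-Mills-Higgs energy on $\R^3$ satisfies a weak
Palais-Smale condition, and that the minimax over noncontractible loops and
spheres of fields produces finite energy solutions, for any compact gauge
group. We also prove that the electroweak sphaleron and the multisphalerons
exist, and are unstable, for every mixing angle and every Higgs mass.
\end{abstract}

\section*{Introduction}

We are concerned with the static Yang-Mills-Higgs system
\begin{equation}\label{eq}
\sum_i D_iF_{ij}=J_j\quad(j=1,2,3),\qquad \sum_i D_iD_i\Phi=V'(\Phi),\qquad x\in\R^3 .
\end{equation}
Here $G$ is a compact connected Lie group acting orthogonally on $\R^m$. Its Lie
algebra $\g$ carries an invariant scalar product, which encodes the coupling
constants. The unknown is $u=(A,\Phi):\R^3\to\g^3\times\R^m$, and
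\[
D_i=\partial_i+A_i,\quad F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],\quad
\langle J_j,\xi\rangle=\langle D_j\Phi,\xi\Phi\rangle\ \hbox{ for }\xi\in\g .
\]
On the potential we make the usual assumptions of a renormalizable Higgs model:
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} $V\ge0$ is a $G$-invariant polynomial of degree four and
$\liminf_{|y|\to\infty}V(y)/|y|^4>0$;
\item\label{V2} $M=V^{-1}(0)$ is a single orbit $G\Phi_0$, and
$\ker V''(\Phi_0)=\g\Phi_0$.
\end{enumerate}
System \eqref{eq} is the Euler-Lagrange system of $E=E_1+E_2+E_3$, where
\[
E_1(u)=\frac12\int\sum_{i<j}|F_{ij}|^2,\qquad E_2(u)=\frac12\int|D\Phi|^2,\qquad
E_3(u)=\int V(\Phi).
\]
By a \emph{solution} we mean a smooth solution with finite energy. It is
\emph{nontrivial} if $E(u)>0$. Its Morse index $\ind(u)$ is the supremum of the
dimensions of the subspaces of $C_c^\infty$ on which $E''(u)$ is negative
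definite, and it is \emph{stable} if $\ind(u)=0$.

The leading example is the bosonic Weinberg-Salam theory:
\begin{equation}\tag{WS}\label{WS}
G=U(2),\qquad \R^m=\C^2,\qquad V(y)=\lambda(|y|^2-1)^2,\quad\lambda>0 .
\end{equation}
The invariant scalar products on $\mathfrak u(2)$ depend on two constants, whose
ratio determines the mixing angle $\theta_W\in(0,\pi/2)$.

In 1983 Manton \cite{M1} found noncontractible loops in the configuration space
of \eqref{WS} and proposed to solve \eqref{eq} by a minimax over them. The
expected unstable solution was named \emph{sphaleron} in \cite{KM}. The height
of the barrier governs the thermal rate of baryon number violation in the
Standard Model. The recipe was soon extended to other theories and to
noncontractible spheres (see \cite{FH,KR}). To our knowledge, two basic questions
have remained open.

The first is whether the minimax really produces solutions. The reviews
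\cite[Section IV]{KR} and \cite[Sections 1 and 3]{M2} stress that, for lack of
compactness, it only suggests candidates. The rigorous minimax results we know
concern $G=SU(2)$ in the adjoint representation. They are due to Taubes
\cite{T1,T2} for $V=0$, to Sibner and Talvacchia \cite{ST} for a positive Higgs
coupling, and to Cheng, Fadel and Lara \cite{CFL}, who work on closed manifolds
and recover solutions on $\R^3$ by blow-up.

The second is whether the electroweak sphaleron exists. In the limiting model
$\theta_W=0$ spherical symmetry reduces \eqref{eq} to ordinary differential
equations \cite{DHN}, and existence was proved by Burzlaff \cite{B}. This
reduction is lost for $\theta_W\ne0$, in particular at the physical angle. There
the sphaleron is known through perturbative and numerical computations
\cite{KM,KKB}, and the multisphalerons through the numerical work \cite{KK}.

The obstacle in the first question is that $E$ may violate the Palais-Smale
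condition at \emph{every} positive level, even up to translations and gauge
transformations. In \eqref{WS} the photon is massless, and a Palais-Smale sequence
can dissolve into a weak magnetic field without losing energy (Remark
\ref{rem:fail}). We get around this with the strategy used by Azzollini \cite{A}
for a quasilinear scalar equation. One proves compactness only for Palais-Smale
sequences with an extra property, and one constructs such a sequence by the
\emph{adding dimension technique} of Jeanjean \cite{J} and Hirata, Ikoma and
Tanaka \cite{HIT}, in which the dilation parameter becomes a new variable. In
\cite{A} the extra information bounds the sequence. Here it has a different role:
it expresses the whole energy through the massive fields, which cannot spread.

\begin{theorem}\label{main1}
Assume \ref{V1}, \ref{V2} and $[\g,\g]\Phi_0\ne\{0\}$. Then \eqref{eq} has a
nontrivial solution.
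\end{theorem}

Thus every spontaneously broken nonabelian gauge symmetry gives rise to a static
solution. Some condition of this kind is needed, since for trivial $G$ Derrick's
identity \eqref{eq:derrick} excludes nontrivial solutions.

Theorem \ref{main1} follows from a description of the minimax levels. Set
$u_0=(0,\Phi_0)$, $H=H^1(\R^3,\g^3\times\R^m)$ and $X=u_0+H$. Let $\cM$ be the
space of continuous maps $\R^3\to M$ tending to $\Phi_0$ at infinity, with the
uniform metric, so that $\pi_{k-1}(\cM)=\pi_{k+2}(M)$. We call
$\sigma\in C(S^{k-1},X)$ \emph{essential} if $E_2=E_3=0$ on its image and its
Higgs component is a continuous map $S^{k-1}\to\cM$ not homotopic to a constant.
Denoting by $\mathbb D^k$ the closed unit ball of $\R^k$, we put
\[
\Gamma=\{\gamma\in C(\mathbb D^k,X)\mid\gamma=\sigma\hbox{ on }S^{k-1}\},\qquad
c(\sigma)=\inf_{\gamma\in\Gamma}\max_{t\in\mathbb D^k}E(\gamma(t)).
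\]

\begin{theorem}\label{main2}
Assume \ref{V1} and \ref{V2}. There is $c_0>0$ with the following property. If
$k\ge1$ and $\pi_{k+2}(M)\ne0$, there exist essential maps $\sigma$ with
$\max E\circ\sigma<c_0$. For each of them $c(\sigma)\ge c_0$, and there are $N\ge1$
nontrivial solutions $u^1,\dots,u^N$ such that
\[
c(\sigma)=\sum_{j=1}^N E(u^j),\qquad \sum_{j=1}^N\ind(u^j)\le k .
\]
\end{theorem}

In \eqref{WS} we can take $k=1$ and let $\sigma(\pm1)$ be two vacua with different
winding numbers. Then $c(\sigma)$ is Manton's barrier. We do not prove that $N=1$.
The index bound shows that the only possible obstruction is a stable soliton:
unless \eqref{WS} has a nontrivial stable solution with energy at most
$c(\sigma)$, the barrier is the energy of one solution of Morse index exactly one.

The answer to the second question needs no such proviso. Let
$\cK=O(2)\times\mathbb Z_2$ be the group generated by the rotations by an angle
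$\varphi$ about the $x_3$-axis, the reflection $x_2\mapsto-x_2$ and the reflection
$x_3\mapsto-x_3$. For an integer $l\ge1$, let $\rho_l$ send these maps,
respectively, to
\[
\diag(e^{il\varphi},1),\qquad\hbox{the complex conjugation of }\C^2,\qquad
\tau=\diag(1,-1).
\]
We say that $u$ is \emph{$l$-symmetric} if it is fixed by the action
\[
s\star u=\big(\rho_l(s)\,((s^{-1})^*A)\,\rho_l(s)^{-1},\ \rho_l(s)\,\Phi\circ s^{-1}\big),
\qquad s\in\cK .
\]
Up to conventions, this is the ansatz of \cite{KKB} for $l=1$ and of \cite{KK} for
$l\ge2$.

\begin{theorem}\label{main3}
Consider \eqref{WS} with any $\lambda>0$ and any gauge couplings. For every
$l\ge1$ the infimum $\mu_l$ of $E$ over the $l$-symmetric configurations is
achieved by a nontrivial solution, and this solution is unstable. Moreover
$\mu_l\to\infty$, so there are infinitely many inequivalent sphalerons.
\end{theorem}

Section \ref{sec1} collects the basic estimates. Section \ref{sec2} contains the
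compactness theory. In Section \ref{sec3} we add the dimension and prove Theorems
\ref{main1} and \ref{main2}. Theorem \ref{main3} is proved in Section \ref{sec4}.
It needs only the local part of Section \ref{sec2}, because the symmetry keeps
some energy at the origin.

\subsection*{Notation}
\begin{itemize}
\item $\hh(u)=\frac12|D\Phi|^2+V(\Phi)$ and $\ee(u)=\frac12|F|^2+\hh(u)$.
\item $\dd(y)$ is the distance of $y\in\R^m$ from $M$.
\item $\cC$ is the set of configurations $u\in H^1_{\rm loc}$ with $E(u)<\infty$,
and $H_c$ is the set of elements of $H$ with compact support.
\item $A$ is also regarded as a $1$-form, and $A_i$ acts on $\g$ by the bracket.
\item A gauge transformation is a map $g\in H^2_{\rm loc}$ with values in $G$. It
acts by $g\cdot u=(gAg^{-1}-dg\,g^{-1},g\Phi)$.
\item $C$ denotes constants depending only on the model. Further dependences are
shown by subscripts.
\end{itemize}

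\section{The functional setting}\label{sec1}

The energy does not control the norm of $H$. As in \cite{T1}, we measure a
variation $w=(a,\phi)$ of $u$ by the gauge invariant norm
\[
\|w\|_u^2=\int\Big(\sum_i|D_iw|^2+|w|^2\Big).
\]
Kato's inequality $|\nabla|w||\le|Dw|$ gives
\begin{equation}\label{eq:kato}
\|w\|_{L^p}\le C\|w\|_u,\qquad 2\le p\le6 .
\end{equation}
For $u\in X$ we have $A\in L^4$. So, by \eqref{eq:kato}, $\|\cdot\|_u$ is an
equivalent norm on $H$, whose scalar product depends continuously on $u$ in
operator norm. For $u\in\cC$ and $\Omega\subset\R^3$ open we set
\[
\|E'(u)\|_\Omega=\sup\{E'(u)[w]\mid w\in H_c,\ \operatorname{supp}w\subset\Omega,\
\|w\|_u\le1\},
\]
and we omit $\Omega$ when it is $\R^3$. This quantity is gauge invariant.

Write $\cF(u)=(F,D\Phi)$. Then
\begin{equation}\label{eq:exp}
\cF(u+w)=\cF(u)+\Lambda_uw+q(w),
\end{equation}
where $\Lambda_uw=(D_ia_j-D_ja_i,\ D_i\phi+a_i\Phi)$ and
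$q(w)=([a_i,a_j],\ a_i\phi)$. Therefore
\begin{align}
E'(u)[w]&=\int\langle\cF(u),\Lambda_uw\rangle+V'(\Phi)[\phi],\label{eq:E1}\\
E''(u)[w,w]&=\int|\Lambda_uw|^2+2\langle\cF(u),q(w)\rangle+V''(\Phi)[\phi,\phi].\label{eq:E2}
\end{align}

\begin{lemma}\label{le:poly}
If $E(u)\le L$, each $E_i(u+w)$ is a polynomial of degree at most four in
$w\in H_c$, whose coefficients are multilinear forms bounded by $C_L$ with respect
to $\|\cdot\|_u$. If $u\in X$, the same holds for $w\in H$. In particular the $E_i$
are smooth on $X$.
\end{lemma}

\begin{proof}
By \ref{V1} and \ref{V2},
\[
\dd^2+\dd^4\le CV,\quad |V'|\le C(\dd+\dd^3),\quad |V''|\le C(1+\dd^2),\quad
|V'''|\le C(1+\dd).
\]
So $\dd(\Phi)$ is bounded by $C_L$ in $L^2\cap L^4$, and the claim for $E_3$ follows
from H\"older's inequality and \eqref{eq:kato}. Since
$|\Phi|\le|\Phi_0|+\dd(\Phi)$, we also have $\|\Lambda_uw\|_{L^2}\le C_L\|w\|_u$ and
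$\|q(w)\|_{L^2}\le C\|w\|_u^2$. We conclude by \eqref{eq:exp}.
\end{proof}

We recall Uhlenbeck's theorems \cite{U}; for part (b) see \cite[Theorem A$'$]{W}.

\begin{theorem}\label{th:U}
{\rm(a)} There is $\eps_0>0$ such that, if $B$ is a ball of radius $r$,
$A\in H^1(B)$ and $r\int_B|F|^2\le\eps_0$, then after a gauge transformation in
$H^2(B,G)$ we have $\operatorname{div}A=0$ and
$\|A\|_{H^1(B)}\le C_r\|F\|_{L^2(B)}$.

{\rm(b)} A sequence of $H^1_{\rm loc}$ connections on $\R^3$ with curvatures bounded
in $L^2$ has a subsequence which, after gauge transformations, converges weakly in
$H^1_{\rm loc}$.
\end{theorem}

\begin{lemma}\label{le:gauge}
For every $R\ge1$ there is $\delta_R\in(0,1]$ such that, if $B$ is a ball of radius
$2R$ and $t^2=\int_B\ee(u)\le\delta_R$, then $\|g\cdot u-u_0\|_{H^1(B)}\le C_Rt$ for
some $g\in H^2(B,G)$.
\end{lemma}

\begin{proof}
All norms are taken on $B$. In the gauge of Theorem \ref{th:U}(a),
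$\|A\|_{H^1}\le C_Rt$. As $\|\Phi\|_{L^4}\le C_R$, we get
$\|\nabla\Phi\|_{L^2}=\|D\Phi-A\Phi\|_{L^2}\le C_Rt$. By Poincar\'e's inequality the
mean value $\bar\Phi$ satisfies $\|\Phi-\bar\Phi\|_{H^1}\le C_Rt$. Since
$\|\dd(\Phi)\|_{L^2}\le Ct$, also $\dd(\bar\Phi)\le C_Rt$. A constant gauge
transformation moves a point of $M$ closest to $\bar\Phi$ to $\Phi_0$.
\end{proof}

The next facts are classical (compare \cite{JT}). We include the argument because
we need uniform bounds.

\begin{proposition}\label{pr:reg}
Let $u\in\cC$, $E(u)\le L$ and $\|E'(u)\|=0$. Then $u$ is gauge equivalent to a
smooth solution, $|\Phi|^2$ is real analytic, $|F|+|D\Phi|+|\Phi|\le C_L$, and
$\dd(\Phi)\to0$ at infinity. Moreover
\begin{equation}\label{eq:derrick}
P(u):=-E_1(u)+E_2(u)+3E_3(u)=0 .
\end{equation}
\end{proposition}

\begin{proof}
On any ball of a small radius depending only on $L$, Theorem \ref{th:U}(a) gives a
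gauge in which $\|u\|_{H^1}\le C_L$ and \eqref{eq} reads
$\Delta u=\mathcal N(u,\nabla u)$. Here $\mathcal N$ is a polynomial and
$|\mathcal N|\le C(1+|u||\nabla u|+|u|^3)$. So $\mathcal N\in L^{3/2}$ and, in the
interior, $u\in W^{2,3/2}\subset W^{1,3}$. Then $\mathcal N\in L^p$ for all $p<3$, so
$u\in W^{1,p}$ for all $p<\infty$. Iterating, $u$ is smooth, with interior bounds
depending only on $L$, and it is analytic by \cite{Mo}. The function $\dd(\Phi)$ is
Lipschitz and in $L^2$, so it vanishes at infinity. The transition maps between
these gauges solve $dg=gA-A'g$ with $A,A'$ smooth, hence they are smooth. They
define a smooth bundle on $\R^3$, and a trivialization of it gives a global smooth
gauge.

By \eqref{eq} and the Bianchi identity, the integrable tensor
\[
T_{ij}=\sum_h\langle F_{ih},F_{jh}\rangle+\langle D_i\Phi,D_j\Phi\rangle-\delta_{ij}\ee(u)
\]
is divergence free. We test it with $\chi(x/R)x$, where $\chi\in C_c^\infty$ equals
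$1$ near $0$, and let $R\to\infty$. This gives $0=\int\operatorname{tr}T=-P(u)$.
\end{proof}

\section{A weak Palais-Smale condition}\label{sec2}

We first explain why ordinary Palais-Smale sequences are of no use.

\begin{remark}\label{rem:fail}
Suppose $\xi\Phi_0=0$ for some $\xi\ne0$, as happens in \eqref{WS}. Given $c>0$, take
a real $1$-form $b\in C_c^\infty$ with $\frac12|\xi|^2\int|db|^2=c$, and set
$u_n=(n^{-1/2}b(x/n)\xi,\Phi_0)$. Then $E(u_n)=c$ and $\|E'(u_n)\|=O(1/n)$, while
$\ee(u_n)\to0$ uniformly. So no nontrivial solution can be extracted from
$(u_n)_n$. Note that $P(u_n)=-c$.
\end{remark}

On bounded sets, however, there is no loss of compactness.

\begin{lemma}\label{le:local}
Let $u_n\in\cC$ have bounded energy and $\|E'(u_n)\|\to0$. Up to a subsequence and to
gauge transformations, there is a solution $u$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $u_n\rightharpoonup u$ in $H^1_{\rm loc}$;
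\item $\cF(u_n)\to\cF(u)$ in $L^2_{\rm loc}$ and $V(\Phi_n)\to V(\Phi)$ in
$L^1_{\rm loc}$;
\item $\|w\|_{u_n}\to\|w\|_u$ and $E''(u_n)[w,w]\to E''(u)[w,w]$ for all
$w\in C_c^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Theorem \ref{th:U}(b). Since $\Phi_n$ is bounded in $L^4_{\rm loc}$, the
gradients $\nabla\Phi_n=D\Phi_n-A_n\Phi_n$ are bounded in $L^2_{\rm loc}$. So we may
assume $u_n\to u$ weakly in $H^1_{\rm loc}$ and strongly in $L^4_{\rm loc}$. Then
$\cF(u_n)\rightharpoonup\cF(u)$ in $L^2$, $V(\Phi_n)\to V(\Phi)$ in $L^1_{\rm loc}$,
$V'(\Phi_n)\to V'(\Phi)$ in $L^{4/3}_{\rm loc}$, and $\Lambda_{u_n}w\to\Lambda_uw$ in
$L^2$ for $w\in H_c$. Hence $u\in\cC$ and $\|E'(u)\|=0$. By Proposition
\ref{pr:reg}, after applying one more gauge transformation to the whole sequence,
$u$ is smooth.

Take $0\le\chi\in C_c^\infty$ and $w_n=\chi(u_n-u)$. The norms $\|w_n\|_{u_n}$ are
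bounded and $w_n\to0$ in $L^4$. By \eqref{eq:exp},
\[
\Lambda_{u_n}w_n=\chi\big(\cF(u_n)-\cF(u)\big)+o(1)\quad\hbox{in }L^2 .
\]
So $E'(u_n)[w_n]\to0$ gives $\int\chi\langle\cF(u_n),\cF(u_n)-\cF(u)\rangle\to0$,
which proves (ii). Finally (iii) follows from \eqref{eq:E2}.
\end{proof}

\begin{definition}\label{def}
We say that $E$ satisfies the weak Palais-Smale condition at the level $c>0$ if
every sequence $(u_n)_n$ in $\cC$ such that
\begin{enumerate}
\item $E(u_n)\to c$,
\item $\|E'(u_n)\|\to0$,
\item $P(u_n)\to0$,
\end{enumerate}
has a subsequence with the following property. There are $N\ge1$ nontrivial
solutions $u^j$, and points $y_n^j$ with $|y_n^i-y_n^j|\to\infty$ for $i\ne j$, such
that $u_n(\cdot+y_n^j)$ converges to $u^j$ as in Lemma \ref{le:local}, up to gauge
transformations, and $c=\sum_jE(u^j)$.
\end{definition}

The third requirement enters through the identity
\begin{equation}\label{eq:EP}
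E+P=2E_2+4E_3\le4\int\hh ,
\end{equation}
in which the curvature no longer appears. The next lemma shows that $\hh$ cannot
spread. Let $U_R(u)$ be the union of the balls $B_R(y)$, $y\in R\mathbb Z^3$, for
which $\int_{B_{2R}(y)}\ee(u)\le\delta_R$.

\begin{lemma}\label{le:mass}
There is $C_*\ge1$ such that, after decreasing the numbers $\delta_R$, for all
$R\ge1$ and $u\in\cC$
\[
\int_{U_R(u)}\hh(u)\le\frac{C_*}{R}E(u)+C_RE(u)^{1/2}\|E'(u)\| .
\]
\end{lemma}

\begin{proof}
Let $B=B_{2R}(y)$ and $t^2=\int_B\ee(u)\le\delta_R$. By Lemma \ref{le:gauge} we may
suppose that $u=u_0+(a,\phi)$ on $B$, with $\|(a,\phi)\|_{H^1(B)}=O(t)$. In this
proof the constants in $O(\cdot)$ may depend on $R$, while $C$ does not.

Let $\p$ be the orthogonal complement of $\{\xi\in\g\mid\xi\Phi_0=0\}$, and let $a^\p$
be the projection of $a$ on $\p$. We decompose $\phi=\xi\Phi_0+\nu$ with
$\xi(x)\in\p$ and $\nu(x)\perp\g\Phi_0$, and we set
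\[
Z=a^\p+d\xi,\qquad \ell=d\phi+a\Phi_0=Z\Phi_0+d\nu,\qquad
V_2=V''(\Phi_0)[\phi,\phi].
\]
Since $Z\Phi_0\perp d\nu$, we have $|Z|\le C|\ell|$. By \ref{V2}, $|\nu|^2\le CV_2$.
By the Sobolev embedding, $\cF(u)=(da,\ell)+O(t^2)$ and
$V'(\Phi)=V''(\Phi_0)\phi+O(t^2)$ in $L^2(B)$, while $V(\Phi)=\frac12V_2+O(t^3)$ in
$L^1(B)$. In particular
\begin{equation}\label{eq:quad}
\int_B\big(|da|^2+|\ell|^2+V_2\big)=2t^2+O(t^3).
\end{equation}
Choose $\chi\in C_c^\infty(B,[0,1])$ with $\chi=1$ on $B_R(y)$ and $|d\chi|\le2/R$.
Our test function is
\[
w=(\chi a^\p-\xi\,d\chi,\ \chi\phi).
\]
It satisfies $\|w\|_u=O(t)$ and
\[
\Lambda_uw=\big(\chi\,da^\p+d\chi\wedge Z,\ \chi\ell+\nu\,d\chi\big)+O(t^2)
\quad\hbox{in }L^2(B).
\]
By \eqref{eq:E1} and \eqref{eq:quad},
\begin{align*}
E'(u)[w]&=\int\chi\big(|da^\p|^2+|\ell|^2+V_2\big)
+\int\big(\langle da,d\chi\wedge Z\rangle+\langle\ell,\nu\,d\chi\rangle\big)+O(t^3)\\
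&\ge2\int_{B_R(y)}\hh(u)-\frac CRt^2-C_Rt^3 .
\end{align*}
We decrease $\delta_R$ so that $C_Rt^3\le t^2/R$, and obtain
\begin{equation}\label{eq:ball}
\int_{B_R(y)}\hh(u)\le\frac CRt^2+C_Rt\,\|E'(u)\|_B .
\end{equation}
The balls $B_{2R}(y)$, $y\in R\mathbb Z^3$, form $64$ families of disjoint balls. In
each family $\sum t^2\le E(u)$ and $\sum\|E'(u)\|_B^2\le\|E'(u)\|^2$, because
variations with disjoint supports are orthogonal. We sum \eqref{eq:ball} and use
the Cauchy-Schwarz inequality.
\end{proof}

The final step follows the concentration-compactness scheme of \cite{Li}.

\begin{theorem}\label{th:ps}
Under \ref{V1} and \ref{V2}, $E$ satisfies the weak Palais-Smale condition at every
level $c>0$.
\end{theorem}

\begin{proof}
Set $e_0=\delta_R$ with $R=8C_*$. If $u$ is a solution and $E(u)\le e_0$, then
$U_R(u)=\R^3$, and \eqref{eq:derrick}, \eqref{eq:EP} and Lemma \ref{le:mass} give
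$E(u)\le\frac12E(u)$. So nontrivial solutions have energy larger than $e_0$.

Let $(u_n)_n$ satisfy 1, 2 and 3. Suppose we have found $N\ge0$ nontrivial limits
$u^j$ with mutually diverging centres $y_n^j$. By Lemma \ref{le:local}(ii),
\begin{equation}\label{eq:lower}
Ne_0\le\sum_jE(u^j)\le c .
\end{equation}
Assume that, along a subsequence, there are $r>0$ and points $y_n$ with
$|y_n-y_n^j|\to\infty$ for all $j$ and $\inf_n\int_{B_r(y_n)}\ee(u_n)>0$. Then Lemma
\ref{le:local}, applied to $u_n(\cdot+y_n)$, provides one more nontrivial limit. By
\eqref{eq:lower} this can happen only finitely many times.

Once the process has stopped, for every $R\ge1$ there is $r>0$ such that
\[
\R^3\setminus U_R(u_n)\subset\bigcup_{j=1}^NB_r(y_n^j)\qquad\hbox{for large }n .
\]
We use Lemma \ref{le:mass} on $U_R(u_n)$ and Lemma \ref{le:local}(ii) on the balls.
Together with $P(u_n)\to0$, \eqref{eq:EP} and $P(u^j)=0$, they give
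\[
c=\lim_n(2E_2+4E_3)(u_n)\le\sum_j(2E_2+4E_3)(u^j)+\frac{4C_*c}R
=\sum_jE(u^j)+\frac{4C_*c}R .
\]
Letting $R\to\infty$ and recalling \eqref{eq:lower}, we get $c=\sum_jE(u^j)$. In
particular $N\ge1$.
\end{proof}

\section{Proof of the minimax theorems}\label{sec3}

It remains to find a sequence as in Definition \ref{def} at the level $c(\sigma)$.
For $\theta\in\R$ we set
\[
\theta*u=\big(e^{-\theta}A(e^{-\theta}\cdot),\ \Phi(e^{-\theta}\cdot)\big).
\]
The map $(\theta,u)\mapsto\theta*u$ is continuous from $\R\times X$ to $X$, and the
auxiliary functional
\begin{equation}\label{eq:aux}
\widetilde E(\theta,u):=E(\theta*u)=e^{-\theta}E_1(u)+e^{\theta}E_2(u)+e^{3\theta}E_3(u)
\end{equation}
is smooth on $\R\times X$, with $\partial_\theta\widetilde E(0,u)=P(u)$.

\begin{lemma}\label{le:sigma}
If $\pi_{k+2}(M)\ne0$, there are essential maps $\sigma$ with $\max E\circ\sigma$
arbitrarily small.
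\end{lemma}

\begin{proof}
Represent a nonzero class of $\pi_{k-1}(\cM)$ by a smooth map
$\Phi:S^{k-1}\times\R^3\to M$ equal to $\Phi_0$ for $|x|\ge1$. Since $M$ is an orbit,
the conditions
\begin{equation}\label{eq:can}
A_i\Phi=-\partial_i\Phi,\qquad A_i\perp\{\xi\in\g\mid\xi\Phi=0\}
\end{equation}
define a unique $A$, which is smooth and vanishes for $|x|\ge1$. For every $\theta$ the
map $\sigma=\theta*(A,\Phi)$ is essential, and its energy is $O(e^{-\theta})$ by
\eqref{eq:aux}.
\end{proof}

As $X$ is an affine space, $\Gamma$ is not empty and $c(\sigma)$ is finite.

\begin{lemma}\label{le:pos}
There is $c_0>0$ such that $c(\sigma)\ge c_0$ for every essential $\sigma$.
\end{lemma}

\begin{proof}
It suffices to find $c_0>0$ and a continuous map
$\Theta:\{u\in X\mid E(u)\le c_0\}\to\cM$ with $\Theta(u)=\Phi$ whenever
$E_2(u)=E_3(u)=0$. Indeed, if $\gamma\in\Gamma$ and $\max E\circ\gamma\le c_0$, then
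$\Theta\circ\gamma$ would contract the Higgs component of $\sigma$.

For $u\in X$, let $\Psi$ be the minimizer of $\int(|D\Psi|^2+|\Psi-\Phi|^2)$ on
$\Phi_0+H^1$. Then
\begin{equation}\label{eq:Psi}
\int\big(|D\Psi|^2+|\Psi-\Phi|^2\big)\le2E_2(u).
\end{equation}
By the Lax-Milgram theorem, $\psi=\Psi-\Phi_0\in H^1$ depends continuously on $u$.
The equation $-\sum_iD_iD_i\Psi+\Psi=\Phi$ is gauge covariant and reads
\begin{equation}\label{eq:psi}
(1-\Delta)\psi=\Phi-\Phi_0+\sum_i\big(2A_i\partial_i\psi
+(\partial_iA_i+A_iA_i)(\Phi_0+\psi)\big).
\end{equation}
The right hand side is in $L^2+L^{3/2}$, so
$\psi\in H^2+W^{2,3/2}\subset W^{1,3}\subset L^{14}$. Then the right hand side is in
$L^2+L^{7/4}$, so $\psi\in H^2+W^{2,7/4}\subset C_0(\R^3)$. Both steps are continuous
in $u$.

Now let $t^2=E(u)$ be small, and let $B$ be any ball of radius $2$. In the gauge of
Lemma \ref{le:gauge} we have $\|u-u_0\|_{H^1(B)}\le Ct$. By \eqref{eq:Psi} and
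\eqref{eq:kato}, also $\|\Psi-\Phi_0\|_{H^1(B)}\le Ct$ in this gauge. The same two
steps, with interior estimates for \eqref{eq:psi}, give $|\Psi-\Phi_0|\le Ct$ at the
centre of $B$. Since $\dd$ is $G$-invariant, $\dd(\Psi)\le Ct$ on $\R^3$. So for small
$c_0$ we can define $\Theta(u)$ as the nearest point projection of $\Psi$ on $M$. If
$E_2(u)=E_3(u)=0$, then $\Theta(u)=\Psi=\Phi$ by \eqref{eq:Psi}.
\end{proof}

We come to the step where the added dimension is used. The idea of recording second
order information on a Palais-Smale sequence is due to Fang and Ghoussoub
\cite{FG}. Since our norm varies with the point, we give a direct proof.

\begin{proposition}\label{pr:seq}
Suppose $c:=c(\sigma)>\max E\circ\sigma$. For every $\eps>0$ there is $u\in X$ such that
\[
|E(u)-c|\le\eps,\qquad P(u)^2+\|E'(u)\|^2\le\eps^2,
\]
and the form $E''(u)[w,w]+\eps\|w\|_u^2$ is not negative definite on any
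$(k+1)$-dimensional subspace of $H$.
\end{proposition}

\begin{proof}
Suppose the claim fails for some $\eps$. We may assume $\eps<1$ and
$c-\eps>\max E\circ\sigma$. Let $\eta\in(0,\eps/4)$, to be fixed later, and take
$\gamma\in\Gamma$ with $\max E\circ\gamma\le c+\eta$.

On $\cH=\R\times H$ we can write $\theta^2+\|w\|^2_{\gamma(t)}=\|S_t(\theta,w)\|^2$,
where $S_t$ is positive, invertible and norm continuous in $t$. Put
\[
f_t(z)=\widetilde E\big((0,\gamma(t))+S_t^{-1}z\big),\qquad z\in\cH,
\]
and let $p_t$ and $Q_t$ be the gradient and the Hessian of $f_t$ at $0$. They are
continuous in $t$, and $\|p_t\|^2=P(\gamma(t))^2+\|E'(\gamma(t))\|^2$. By Lemma
\ref{le:poly} and \eqref{eq:aux} there is $K\ge1$, independent of $\gamma$ and $\eta$,
such that $\|p_t\|,\|Q_t\|\le K$ and
\begin{equation}\label{eq:taylor}
f_t(z)\le f_t(0)+\langle p_t,z\rangle+\tfrac12\langle Q_tz,z\rangle+K\|z\|^3
\qquad\hbox{for }\|z\|\le1 .
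\end{equation}
Consider the compact set $T=\{t\mid f_t(0)\ge c-\eps,\ \|p_t\|\le\eps\}$. For $t\in T$,
our assumption says that $Q_t+\eps$ is negative definite on a subspace of dimension
$k+1$.

\emph{Step 1: a continuous negative direction on $T$.} Let $W_t=(-Q_t-\eps)^+$, in the
sense of functional calculus. This operator is nonnegative and norm continuous in
$t$, and $\langle Q_tz,z\rangle\le-\eps\|z\|^2$ on its range. Since $W_t\ge-Q_t-\eps$,
we can cover $T$ by finitely many compact sets $T_i\subset T$ such that $W_t$ is
positive definite on a fixed $(k+1)$-dimensional subspace $Y_i$ for all $t\in T_i$.
Let $\Pi_i$ be the orthogonal projection on $Y_i$.

The maps $b\in C(T,\cH)$ with $\Pi_iW_tb_t\ne0$ on $T_i$ form an open set, which is also
dense. Indeed $T_i\subset\R^k$ and $\dim Y_i>k$, so by Sard's theorem the map
$t\mapsto\Pi_iW_tb_t$ is a uniform limit on $T_i$ of maps without zeros. As
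$\Pi_iW_t|_{Y_i}$ is invertible, these are obtained by adding to $b$ small
$Y_i$-valued maps, which we extend to $T$ by Tietze's theorem. Intersecting over
$i$, we find $b$ with $\|b_t-p_t\|\le\eta$ and $W_tb_t\ne0$ on $T$. The unit vector
$\omega_t=-W_tb_t/\|W_tb_t\|$ then satisfies
\begin{equation}\label{eq:omega}
\langle p_t,\omega_t\rangle\le\eta,\qquad\langle Q_t\omega_t,\omega_t\rangle\le-\eps .
\end{equation}

\emph{Step 2: the deformation.} Choose continuous $\alpha,\beta:\mathbb D^k\to[0,1]$ with
\begin{align*}
&\alpha=1\hbox{ if }\|p_t\|\le\eps/2, &&\alpha=0\hbox{ if }\|p_t\|\ge\eps,\\
&\beta=1\hbox{ if }f_t(0)\ge c-\eps/2, &&\beta=0\hbox{ if }f_t(0)\le c-\eps .
\end{align*}
Set $r=\eps/(32K)$, $s=\eps/(6K^2)$ and
\[
z_t=\alpha\beta r\,\omega_t-\beta s\,p_t ,
\]
the first term being zero outside $T$. Then $z_t$ is continuous, vanishes on
$S^{k-1}$ and has norm less than $1$. Write $x=\alpha\beta r$ and
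$y=\beta s\|p_t\|\le1/6$. By \eqref{eq:taylor} and \eqref{eq:omega},
\begin{align*}
f_t(z_t)-f_t(0)&\le\eta-\frac{y^2}s-\frac\eps2x^2+Kxy+\frac K2y^2+4K(x^3+y^3)\\
&\le\eta-\frac\eps4x^2-y^2,
\end{align*}
where we used $Kxy\le\frac\eps8x^2+\frac{2K^2}\eps y^2$ and $4Kx^3\le\frac\eps8x^2$.

If $\beta(t)<1$, we get $f_t(z_t)\le c-\eps/4$. If $\beta(t)=1$, then $x=r$ or
$y\ge s\eps/2$, so
\[
f_t(z_t)\le c+2\eta-\tfrac14\min\{\eps r^2,s^2\eps^2\}.
\]
We fix $\eta$ so small that this number is less than $c$. With
$(\theta_t,w_t)=S_t^{-1}z_t$, the map $t\mapsto\theta_t*(\gamma(t)+w_t)$ belongs to
$\Gamma$ and has energy $f_t(z_t)$. This contradicts the definition of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemmas \ref{le:sigma} and \ref{le:pos} give the existence of $\sigma$ and the
inequality $c(\sigma)\ge c_0>\max E\circ\sigma$. Let $u_n$ be given by Proposition
\ref{pr:seq} with $\eps=1/n$. Theorem \ref{th:ps} yields nontrivial solutions
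$u^1,\dots,u^N$ whose energies add up to $c(\sigma)$.

Suppose $\sum_j\ind(u^j)\ge k+1$. Then there are $\kappa>0$ and subspaces
$Y^j\subset C_c^\infty$, of total dimension $k+1$, with
$E''(u^j)[w,w]\le-2\kappa\|w\|_{u^j}^2$ on $Y^j$. Undoing the gauge transformations and
the translations, we turn them into spaces of variations of $u_n$, whose supports
are disjoint for large $n$. By Lemma \ref{le:local}(iii), for large $n$ we have
$E''(u_n)[w,w]\le-\kappa\|w\|_{u_n}^2$ on their direct sum. This is impossible when
$1/n<\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $G'$ be the commutator subgroup of $G$, which is compact and semisimple, and let
$G_0$ be the stabilizer of $\Phi_0$. The orbit $M'=G'\Phi_0$ is a closed manifold of
positive dimension with finite fundamental group. It is the fibre of the bundle
$M=G/G_0\to G/(G'G_0)$, whose base is a torus or a point. So $\pi_j(M)=\pi_j(M')$ for
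$j\ge2$. By a theorem of Serre \cite{Se}, a closed simply connected manifold of
positive dimension has infinitely many nonzero homotopy groups. Applying this to the
universal cover of $M'$, we find $k\ge1$ with $\pi_{k+2}(M)\ne0$. Theorem \ref{main2}
concludes the proof.
\end{proof}

\section{The electroweak sphalerons}\label{sec4}

From now on we consider \eqref{WS}. The action $\star$ preserves $E$, and
$\|s\star w\|_{s\star u}=\|w\|_u$. Let $\Sigma=\{x_3=0\}$. A smooth $l$-symmetric
configuration, with $\Phi=(\Phi^1,\Phi^2)$, satisfies
\begin{align}
&\Phi^1=0\ \hbox{ and }A_3\hbox{ is diagonal}&&\hbox{on the $x_3$-axis},\label{eq:axis}\\
&\Phi^2=0\ \hbox{ and }A_1,A_2\hbox{ are diagonal}&&\hbox{on }\Sigma.\label{eq:plane}
\end{align}
In particular $\Phi(0)=0$, so its energy is positive.

\begin{lemma}\label{le:min}
The value $\mu_l$ is achieved by an $l$-symmetric solution in the radial gauge
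$\sum_ix_iA_i=0$, and $\mu_l\to\infty$.
\end{lemma}

\begin{proof}
For $x\ne0$ let $\Phi$ be the unit vector in the direction of
$((x_1+ix_2)^l,\,x_3|x|^{l-1})$, and define $A$ by \eqref{eq:can}. Then $\hh=0$ and
$|F|\le C_l|x|^{-2}$. Multiplying $(A,\Phi)$ by a smooth radial function which is $0$
near the origin and $1$ near infinity, we see that $\mu_l<\infty$.

Let $(u_n)_n$ be a minimizing sequence in $\cC$. Averaging $w\in H_c$ over $\cK$ does not
change $E'(u_n)[w]$ and does not increase $\|w\|_{u_n}$. So Lemma \ref{le:poly} gives
$\mu_l\le E(u_n)-t\|E'(u_n)\|+C_lt^2$ for $t\in[0,1]$, whence $\|E'(u_n)\|\to0$. By Lemma
\ref{le:local}, along a subsequence $v_n=g_n\cdot u_n\rightharpoonup u$, where $u$ is a
solution and $E(u)\le\mu_l$. We compose the $g_n$ with a fixed smooth gauge
transformation, given by parallel transport along rays, so that $u$ is in the radial
gauge. Passing to a subsequence and composing with a constant, we may also assume
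$g_n(0)\to1$.

For $s\in\cK$ we have $s\star v_n=h_n\cdot v_n$, where
\[
h_n=\rho_l(s)\,(g_n\circ s^{-1})\,\rho_l(s)^{-1}g_n^{-1},\qquad h_n(0)\to1 .
\]
If $A_n$ and $A_n'$ are the connections of $v_n$ and $s\star v_n$, then
$dh_n=h_nA_n-A_n'h_n$ is bounded in $L^6_{\rm loc}$. So a subsequence of $h_n$ converges
locally uniformly to a map $h$ with $h(0)=1$ and $s\star u=h\cdot u$, and $h$ is smooth.
Both $u$ and $s\star u$ are in the radial gauge, so $x\cdot\nabla h=0$ and $h\equiv1$.
Thus $u$ is $l$-symmetric and $E(u)=\mu_l$.

Suppose that $\mu_l\le L$ for infinitely many $l$. In the radial gauge
$A_j(x)=\int_0^1t\sum_ix_iF_{ij}(tx)\,dt$, so Proposition \ref{pr:reg} gives
$|\nabla\Phi|\le C_L(1+|x|)$ for the corresponding minimizers. On $\Sigma$, by
\eqref{eq:plane},
\[
l|\Phi|=|\partial_\varphi\Phi|\le C_L|x|(1+|x|).
\]
Given $R$, for large $l$ we then have $|\Phi|\le1/4$ on $\Sigma\cap B_R(0)$. Since
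$|\nabla|\Phi||\le|D\Phi|\le C_L$, it follows that $|\Phi|\le1/2$ on a cylinder of radius
$R$ and height $1/(4C_L)$. For large $R$ this contradicts $E_3\le L$.
\end{proof}

To prove instability we rotate the electromagnetic phase in one half-space only.
Twisting a relative phase is Taubes' mechanism for the monopole-antimonopole pair
\cite{T1}. Combining a half-space variation with unique continuation is in the
spirit of Lopes \cite{Lo}.

\begin{proposition}\label{pr:unst}
Every $l$-symmetric solution $u$ is unstable.
\end{proposition}

\begin{proof}
Suppose that $Q=E''(u)$ is nonnegative on $C_c^\infty$, and hence on $H_c$. We apply the
gauge transformation defined by $\partial_3g=gA_3$ and $g=1$ on $\Sigma$, which makes
$A_3=0$. Property \eqref{eq:plane} is preserved because $g=1$ on $\Sigma$. Property
\eqref{eq:axis} is preserved because $g$ is diagonal on the axis.

Let $\xi=\diag(0,i)$, and let $\zeta=\zeta(x_3)\in C_c^\infty(-1,1)$ be equal to $1$ near
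$0$. Consider
\[
w=(a,\phi)=\frac{d}{dt}\Big|_{t=0}e^{t\zeta\xi}\cdot u
=\big(\zeta[\xi,A]-\zeta'\xi\,dx_3,\ \zeta\xi\Phi\big).
\]
All the $e^{t\zeta\xi}\cdot u$ solve \eqref{eq}, so $w$ solves the linearized system:
$Q[w,v]=0$ for every $v\in H_c$. By \eqref{eq:plane}, $w=0$ on $\Sigma$. Moreover $w$ is
bounded, since $\partial_3[\xi,A_i]=[\xi,F_{3i}]$ and $F$, $\Phi$ are bounded.

Let $w^+$ be equal to $w$ for $x_3>0$ and to $0$ elsewhere. It is locally Lipschitz. For
a Lipschitz function $\chi(x_1,x_2)$ with compact support in $\R^2$, both $\chi w^+$ and
$\chi^2w^+$ belong to $H_c$, and \eqref{eq:E2} gives
\[
Q[\chi w^+,\chi w^+]=Q[w,\chi^2w^+]
+\int_{x_3>0}\big(|d\chi\wedge a|^2+|d\chi|^2|\phi|^2\big)
\le C_u\int_{\R^2}|d\chi|^2 .
\]
In the plane there are logarithmic cut-off functions $\chi_n$, equal to $1$ on the disc
of radius $n$, with $\int_{\R^2}|d\chi_n|^2\to0$. Let $v=(b,\psi)\in C_c^\infty$. Since
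$Q\ge0$, for large $n$
\[
Q[w^+,v]^2=Q[\chi_nw^+,v]^2\le Q[\chi_nw^+,\chi_nw^+]\,Q[v,v]\to0 .
\]
So $Q[w^+,v]=0$. We integrate by parts in $\{x_3>0\}$. As $w$ solves the linearized system
and vanishes on $\Sigma$, we are left with
\[
\int_\Sigma\Big(\sum_{i=1,2}\langle\partial_3a_i,b_i\rangle
+\langle\partial_3\phi,\psi\rangle\Big)=0 .
\]
Since $v$ is arbitrary, on $\Sigma$ the matrices $\partial_3A_1$ and $\partial_3A_2$ are
diagonal and $\partial_3\Phi^2=0$.

Together with \eqref{eq:plane}, this means that the solutions $u$ and $\tau\cdot u$ have the
same values and the same normal derivatives on $\Sigma$. When $A_3=0$, system \eqref{eq}
expresses $\partial_3^2(A_1,A_2,\Phi)$ as a polynomial in $(A_1,A_2,\Phi)$ and its
derivatives with respect to $x_1,x_2$. By induction, all derivatives of $u$ and
$\tau\cdot u$ agree on $\Sigma$. Hence $\Phi^2$ vanishes to infinite order there. By
\eqref{eq:axis}, the function $x_3\mapsto|\Phi(0,0,x_3)|^2$ vanishes to infinite order at
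$0$. But by Proposition \ref{pr:reg} it is real analytic and tends to $1$ at infinity, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Lemma \ref{le:min} provides the minimizers and shows that their energies diverge. They
are nontrivial because $\Phi(0)=0$, and unstable by Proposition \ref{pr:unst}.
\end{proof}

\end{document}
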